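\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\mer{\mathcal{M}}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\title[On the differential nature of some $q$-series]{Differential independence of the odd $q$-zeta values and of mock theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the series $\zeta_q(s)=\sum\sigma_{s-1}(n)q^n$ as functions of $q$. We prove that $\zeta_q(1),\zeta_q(3),\zeta_q(5),\ldots$ and all their derivatives are algebraically independent over the field generated by $q$ and the quasimodular forms. This solves, in a stronger form, a problem posed by Zudilin in 2002. It follows that the generating series of the divisor function and of plane partitions satisfy no algebraic differential equation. We prove the same for Ramanujan's mock theta functions, and we determine which mock modular forms and which Lambert series with periodic coefficients are differentially algebraic. The method comes from the theory of quadrant walks: an analytic continuation, followed by a Galois argument for difference equations.
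\end{abstract}

\maketitle

\section*{Introduction}

Fix a complex number $s$ and form the generating series of the divisor sums $\sigma_{s-1}(n)=\sum_{d\mid n}d^{s-1}$:
\begin{equation}
\label{eq:zeta}
\zeta_q(s)=\sum_{n\geq1}\sigma_{s-1}(n)q^n=\sum_{m,n\geq1}n^{s-1}q^{mn},\qquad |q|<1.
\end{equation}
For instance $\zeta_q(1)=q+2q^2+2q^3+3q^4+2q^5+4q^6+\cdots$ counts divisors. These series are called $q$-zeta values, because $(1-q)^s\zeta_q(s)\to(s-1)!\,\zeta(s)$ as $q\to1^-$ for every integer $s\geq2$.

The series with $s=2,4,6,\ldots$ are Eisenstein series, up to additive constants. They are polynomials in $\zeta_q(2),\zeta_q(4),\zeta_q(6)$. These three functions satisfy Ramanujan's differential system, and they are algebraically independent over $\C(q)$ by a theorem of Mahler \cite{Ma}. The odd ones are not modular. The following question is the $q$-analogue of the conjecture that $\pi,\zeta(3),\zeta(5),\ldots$ are algebraically independent.

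\begin{problem}[Zudilin \cite{Zu}]
Prove that $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ and all the odd $q$-zeta values $\zeta_q(1),\zeta_q(3),\zeta_q(5),\ldots$ are algebraically independent over $\C(q)$.
\end{problem}

We shall answer a finer question, in which derivatives are allowed. A family of functions is \emph{differentially independent} over a differential field if its members and all their derivatives are algebraically independent over that field. A single function which is differentially independent over $\C(q)$ is \emph{differentially transcendental}; otherwise it is \emph{differentially algebraic}.

\subsection*{Motivations to consider derivatives}
First, the transcendence theory of the even $q$-zeta values rests on Ramanujan's system \cite{Ne}, and one would like to know whether the odd ones fit into any similar system. Second, the generating series of partitions is differentially algebraic, being essentially modular. For MacMahon's series $M(q)=\prod(1-q^n)^{-n}$, which counts plane partitions, one has $qM'/M=\zeta_q(3)$, so the nature of $M$ is that of an odd $q$-zeta value. Third, every modular form satisfies an algebraic differential equation, and it is natural to ask whether Ramanujan's mock theta functions share this property.

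\subsection*{Literature}
Pupyrev \cite{Pu} proved that $\zeta_q(1),\zeta_q(2),\ldots$ are linearly independent over $\C(q)$, and obtained partial results on their algebraic independence. Irrationality results for their values are in \cite{KRZ}. To the best of our knowledge Zudilin's problem has remained open, and differential transcendence was not known for any odd $q$-zeta value, nor for any mock theta function. A natural boundary on the unit circle rules out linear differential equations, but the example of modular forms shows that it does not rule out nonlinear ones.

The way in which these series fail to be modular is well understood. The difference between such a series and its image under $\tau\mapsto-1/\tau$, where $q=e^{2\pi i\tau}$, continues analytically across a real half-line. For \eqref{eq:zeta} this is due to Lewis and Zagier \cite{LZ} and to Bettin and Conrey \cite{BC}; twisted series are studied in \cite{Fo,BD}. For mock theta functions it follows from the work of Zwegers \cite{Zw}. Such functions are now called holomorphic quantum modular forms \cite{GZ}.

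Proofs of differential transcendence through difference equations go back to H\"older's theorem on the gamma function, and now rely on the Galois theory of Hardouin and Singer \cite{HS}. The general theorem of \cite{ADH} applies to series such as $\sum xq^n/(1-xq^n)$, but as functions of $x$ with $q$ fixed. It says nothing about the function of $q$ obtained at $x=1$. For walks in the quadrant, the Galois method was introduced in \cite{DHRS}. Dreyfus and Raschel \cite{DR} extended it to weighted walks by proving the necessary analytic continuation; see \cite{HS2,DER} for later developments.

\subsection*{Main results}
We follow the scheme of \cite{DR}. There, two unknown functions, each invariant under an involution, add up to a known function. After analytic continuation this becomes a difference equation $f(\omega+\omega_3)-f(\omega)=b(\omega)$. If $f$ is differentially algebraic, some linear combination of derivatives of $b$ must telescope, and the poles of $b$ can be used to exclude this.

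Our \emph{first result}, Theorem~\ref{thm:criterion}, is a criterion of the same kind for $q$-series. The two involutions are replaced by two parabolic M\"obius maps, and the elliptic functions by functions which continue across the positive real axis. The new difficulty is that no nonzero vector field in the base field is invariant under both maps, so there is no derivation with which to run the argument. We obtain one by adjoining two auxiliary variables.

Our \emph{second result} is that the odd $q$-zeta values are differentially independent (Theorem~\ref{thm:zeta}), which solves Zudilin's problem (Corollary~\ref{cor:zudilin}). Theorems~\ref{thm:periodic} and~\ref{thm:mock} give the corresponding statements for Lambert series with periodic coefficients and for mock modular forms. These are statements about functions; we claim nothing about their values at a given $q$.

Our \emph{third result} is a classification (Theorem~\ref{thm:classification} and Corollary~\ref{cor:product}). The series $\zeta_q(s)$ is differentially algebraic exactly when $s$ is an even integer. A mock modular form of weight $k<2$ with nonzero shadow is differentially algebraic exactly when $k\in\{0,-1,-2,\ldots\}$. A product $\prod(1-q^n)^{-a(n)}$, with $a$ a quasi-polynomial, is differentially algebraic exactly when $a$ is even.

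\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:period}: the functional equation, and the two difference equations that it implies.
\item Section~\ref{sec:continuation}: proof of the functional equation for Lambert series and mock modular forms. The continuations are essentially known; we prove them with the bounds and the nondegeneracy that we need.
\item Section~\ref{sec:independence}: the criterion and its three applications.
\item Section~\ref{sec:algebraicity}: the differentially algebraic cases.
\end{itemize}

\section{Period function of a series}
\label{sec:period}

\subsection{Functional equation}
Let $\HH$ be the upper half-plane. We write $q^\nu=e^{2\pi i\nu\tau}$ for $\tau\in\HH$, and all other powers and logarithms are principal. From now on derivatives are taken with respect to $\tau$. This does not affect the above notions, since $d/d\tau=2\pi i\,q\,d/dq$. Set
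\begin{equation*}
V=\{\tau\neq0:|\arg\tau|<\pi/4\},\qquad \Sigma=\HH\cup V.
\end{equation*}
Let $K$ be the field of meromorphic functions on $\Sigma$. It is a differential subfield of the field $\mer$ of meromorphic functions on $\HH$, and it contains $\C(q)$.

A function is \emph{moderate} if it is holomorphic on $\Sigma$ and is $O(|\tau|^B+|\tau|^{-B})$ on $V$, for some $B$. It is \emph{elementary} if it is a finite linear combination of functions $\tau^a(\log\tau)^j$, with $a\in\C$ and $j\in\Z_{\geq0}$. Elementary functions are moderate.

\begin{defi}
\label{def:admissible}
A holomorphic function $f$ on $\HH$ is \emph{admissible of weight} $s\in\C$ if there exist a holomorphic function $\widetilde f$ on $\HH$, an integer $N\geq1$ and a moderate function $\psi$ such that $f$ and $\widetilde f$ are $N$-periodic and
\begin{equation}
\label{eq:funceq}
f(\tau)-\tau^{-s}\widetilde f(-1/\tau)=\psi(\tau),\qquad\tau\in\HH.
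\end{equation}
We call $\psi$ a \emph{period function} of $f$.
\end{defi}

The integer $N$ may be replaced by any multiple. We therefore use a common $N$ whenever finitely many admissible functions are involved. The admissible functions of a given weight form a vector space.

\subsection{The two substitutions}
The maps
\begin{equation*}
\gamma_1(\tau)=\tau+N\quad\text{and}\quad\gamma_2(\tau)=\frac{\tau}{N\tau+1}=\frac1{N+1/\tau}
\end{equation*}
send each of $\HH$ and $V$ into itself. Hence the operators
\begin{equation*}
h|_s\gamma_1=h\circ\gamma_1\quad\text{and}\quad h|_s\gamma_2=(N\tau+1)^{-s}\,h\circ\gamma_2
\end{equation*}
send each of $\mer$ and $K$ into itself. Each term on the left of \eqref{eq:funceq} is invariant under one of them, which leads to the following.

\begin{lemma}
\label{lem:difference}
If $f$ is admissible of weight $s$ with period function $\psi$, then
\begin{equation*}
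f|_s\gamma_1-f=0\quad\text{and}\quad f|_s\gamma_2-f=\psi|_s\gamma_2-\psi\in K.
\end{equation*}
\end{lemma}

\begin{proof}
The identity $\gamma_2(\tau)^{-s}=\tau^{-s}(N\tau+1)^s$ holds for $\tau>0$, hence on $\Sigma$. Moreover $-1/\gamma_2(\tau)=-1/\tau-N$. So a function $\tau^{-s}u(-1/\tau)$ on $\HH$ is invariant under $|_s\gamma_2$ if and only if $u$ is $N$-periodic. Apply this to $u=\widetilde f$ in \eqref{eq:funceq}.
\end{proof}

The next lemma plays the role of the analysis of poles in \cite{DHRS,DR}. It exploits the fact that $\gamma_2$ sends $\infty$ to an interior point of $\Sigma$.

\begin{lemma}
\label{lem:rigid}
Let $s\in\C$.
\begin{enumerate}
\item Let $h\in K$ be $N$-periodic. If $h|_s\gamma_2-h$ has at most polynomial growth as $\tau\to\infty$ in $V$, then $h$ is constant.
\item If $\chi$ is moderate and $\chi|_s\gamma_2=\chi$, then $\chi\in\C\tau^{-s}$.
\end{enumerate}
\end{lemma}

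\begin{proof}
Let $u$ be meromorphic on $V$, $N$-periodic, and $O(|\tau|^B)$ as $\tau\to\infty$ in $V$. Cauchy's inequality on the disk $|\tau-x|\leq x/2$ gives $u^{(n)}(x)=O(x^{B-n})$ as $x\to+\infty$. For $n>B$ the periodic function $u^{(n)}$ therefore vanishes. Thus $u$ is a periodic polynomial, that is, a constant.

For (1), note that $h$ is meromorphic at $1/N$ and that $\gamma_2(\tau)-1/N=-1/(N(N\tau+1))$. So $h|_s\gamma_2$ has at most polynomial growth at infinity in $V$. The same then holds for $h$, and we take $u=h$.

For (2), take $u(\tau)=\tau^{-s}\chi(1/\tau)$. It has at most polynomial growth, and it is $N$-periodic because $\gamma_2(1/\tau)=1/(\tau+N)$.
\end{proof}

\subsection{Nondegenerate series}
By Lemmas~\ref{lem:difference} and~\ref{lem:rigid}(2), two period functions of $f$ in weight $s$ differ by a multiple of $\tau^{-s}$. So the following notion does not depend on the choice of $\psi$.

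\begin{defi}
An admissible function of weight $s$ is \emph{degenerate} if its period function belongs to $\C+\C\tau^{-1}+\C\tau^{-s}$.
\end{defi}

The zero function and the series $\zeta_q(2),\zeta_q(4),\ldots$ are degenerate.

\section{Analytic continuation of the period functions}
\label{sec:continuation}

\subsection{Lambert series}
A periodic function $\alpha:\Z\to\C$ has \emph{parity} $\eps\in\{0,1\}$ if $\alpha(-m)=(-1)^\eps\alpha(m)$. The series $L(\alpha,w)=\sum_{m\geq1}\alpha(m)m^{-w}$ continues to $\C$, with at most one pole (at $w=1$) and polynomial growth in vertical strips. If $\alpha$ has period $M$ and parity $\eps$, Hurwitz's formula \cite[Chapter 12]{Ap} gives
\begin{equation}
\label{eq:hurwitz}
L(\alpha,1-w)=\Bigl(\frac M{2\pi}\Bigr)^w\Gamma(w)\cos\frac{\pi(w-\eps)}2\,L(\widehat\alpha,w),
\end{equation}
where $\widehat\alpha(n)=\frac2M\sum_{m=1}^M\alpha(m)\cos(2\pi mn/M-\pi\eps/2)$. By Fourier inversion, $\alpha\mapsto\widehat\alpha$ is a bijection of the space of $M$-periodic functions of parity $\eps$.

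We write $\int_{(c)}$ for the integral along the line $\re w=c$, oriented upwards. The Mellin transform argument below is that of \cite{LZ,BC}, with periodic coefficients inserted.

\begin{propo}
\label{prop:lambert}
Let $s\in\C$, and let $\alpha,\beta$ be periodic, of parities $\eps,\eta$. Put
\begin{equation*}
f=\sum_{m,n\geq1}\alpha(m)\beta(n)n^{s-1}q^{mn}\quad\text{and}\quad D(w)=L(\alpha,w)L(\beta,w-s+1).
\end{equation*}
Fix $c>\max(1,\re s)$ with $c-\re s\notin\Z$. Then $f$ is admissible of weight $s$. It has a period function which is the sum of an elementary function and of
\begin{equation}
\label{eq:psi_lambert}
\frac{i^{1+\eps}\sin\frac\pi2(s-\eps-\eta)}{2\pi i}\int_{(c)}\frac{\Gamma(w)D(w)}{\cos\frac\pi2(w-s+\eta)}\,(2\pi\tau)^{-w}\,dw.
\end{equation}
\end{propo}

\begin{proof}
Let $M$ be a common period, write $\alpha=\widehat{\alpha_0}$, and set
\begin{equation*}
f^*=M^{-s}\sum_{m,n\geq1}\widehat\beta(m)\alpha_0(n)n^{s-1}q^{mn/M^2},\qquad D^*(w)=M^{2w-s}L(\widehat\beta,w)L(\alpha_0,w-s+1).
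\end{equation*}
Put $\Lambda(w)=(2\pi)^{-w}\Gamma(w)D(w)$, and define $\Lambda^*$ from $D^*$ in the same way. Put also
\begin{equation*}
\theta_1=\tfrac\pi2(w-\eps)\quad\text{and}\quad\theta_2=\tfrac\pi2(w-s+\eta).
\end{equation*}
Two applications of \eqref{eq:hurwitz} give
\begin{equation}
\label{eq:Lambda}
\Lambda(w)\cos\theta_1=M^{-w}L(\alpha_0,1-w)L(\beta,w-s+1)=\Lambda^*(s-w)\cos\theta_2.
\end{equation}
For $\tau\in\HH$, Mellin inversion gives
\begin{equation*}
f(\tau)=\frac1{2\pi i}\int_{(c)}\Lambda(w)(-i\tau)^{-w}dw=\frac{i^\eps}{2\pi i}\int_{(c)}\Lambda(w)e^{i\theta_1}\tau^{-w}dw,
\end{equation*}
and likewise $f^*(-1/\tau)=\frac1{2\pi i}\int_{(c)}\Lambda^*(w)(-i\tau)^wdw$. Let $\widetilde f=i^{\eps+\eta}f^*$, which is $M^2$-periodic. Changing $w$ into $s-w$ and using \eqref{eq:Lambda}, we find
\begin{equation*}
\tau^{-s}\widetilde f(-1/\tau)=\frac{i^\eps}{2\pi i}\int_{(\re s-c)}\Lambda(w)\frac{\cos\theta_1}{\cos\theta_2}\,e^{i\theta_2}\tau^{-w}dw.
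\end{equation*}
By Stirling's formula, this integrand decays exponentially in vertical strips when $\tau\in\HH$. We move the line of integration to $\re w=c$. It crosses finitely many poles, whose residues are elementary functions of $\tau$. We then subtract, using
\begin{equation*}
e^{i\theta_1}\cos\theta_2-e^{i\theta_2}\cos\theta_1=i\sin(\theta_1-\theta_2)=i\sin\tfrac\pi2(s-\eps-\eta).
\end{equation*}
This proves \eqref{eq:funceq}, with $\psi$ as announced. The integrand of \eqref{eq:psi_lambert} is bounded by a polynomial in $|\im w|$ times $|\tau|^{-c}e^{-(\pi-|\arg\tau|)|\im w|}$. So \eqref{eq:psi_lambert} is moderate.
\end{proof}

For an integer $k\geq1$, let $\mathcal E_k^{\pm}$ be the space of all series
\begin{equation*}
\sum_{m,n\geq1}\phi(m,n)\,n^{k-1}q^{mn},
\end{equation*}
where $\phi:\Z^2\to\C$ is periodic in both variables and $\phi(-m,-n)=\pm(-1)^k\phi(m,n)$. Thus $\zeta_q(k)$ lies in $\mathcal E_k^+$ for even $k$, and in $\mathcal E_k^-$ for odd $k$.

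\begin{coro}
\label{cor:lambert}
The following functions are admissible and nondegenerate:
\begin{enumerate}
\item $\zeta_q(s)$, in weight $s$, for every $s\in\C\setminus2\Z$;
\item every nonzero element of $\mathcal E_k^-$, in weight $k$.
\end{enumerate}
\end{coro}

\begin{proof}
Let $\Phi$ be continuous and exponentially decaying on the line $\re w=c$, and suppose that $\int_{(c)}\Phi(w)x^{-w}dw$ is an elementary function of $x>0$. This function is annihilated by $P(-x\,d/dx)$ for some nonzero polynomial $P$. By injectivity of the Fourier transform $P\Phi=0$, so $\Phi=0$.

For (1), apply this observation to \eqref{eq:psi_lambert} with $\alpha=\beta=1$. The factor $\sin(\pi s/2)$ is nonzero, so the period function is not elementary.

For (2), write $\phi$ as a sum of products $\alpha(m)\beta(n)$ whose parities satisfy $\eps+\eta\equiv k-1\pmod 2$. Grouping these according to $\eta$ gives $f=f_0+f_1$. Let $D_0,D_1$ be the Dirichlet series having the same coefficients as $f_0,f_1$. If $f$ is degenerate, then by Proposition~\ref{prop:lambert} and the observation above,
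\begin{equation*}
\frac{c_0D_0(w)}{\cos\frac\pi2(w-k)}+\frac{c_1D_1(w)}{\cos\frac\pi2(w-k+1)}=0
\end{equation*}
for some nonzero constants $c_0,c_1$. This holds for $\re w=c$, hence for $\re w>k$. The two cosines have no common zero. So each of $D_0,D_1$ vanishes along a sequence of integers tending to $+\infty$, and is therefore zero. Hence $f=0$.
\end{proof}

\subsection{Mock modular forms}
All our modular forms have weight in $\frac12\Z$, on some subgroup of finite index of $\mathrm{SL}_2(\Z)$, with a multiplier system of finite order. They are holomorphic on $\HH$ and at the cusps. We call them weakly holomorphic when poles at the cusps are allowed.

Fix $k\in\frac12\Z$ with $k<2$. Let $G(z)=\sum_{\nu\geq0}G_\nu e^{2\pi i\nu z}$ be a modular form of weight $2-k$; the exponents $\nu$ are rational with bounded denominators. For $\tau,z\in\HH$ put $X=-i(\tau+z)$ and
\begin{equation}
\label{eq:I}
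I_G(\tau,z)=\int_0^\infty\frac{G(z+iv)-G_0}{(X+v)^k}\,dv+G_0\,\ell_k(X),
\end{equation}
where $\ell_k(X)=X^{1-k}/(k-1)$ if $k\neq1$, and $\ell_1(X)=-\log X$. The integrand depends on $z$ and $v$ only through $z+iv$, so
\begin{equation}
\label{eq:dI}
\partial_zI_G(\tau,z)=iG(z)X^{-k}.
\end{equation}
The following is the usual definition \cite{Za3,BFOR}, up to a constant factor in the shadow.

\begin{defi}
Let $g$ be a modular form of weight $2-k$, and let $G(z)=\overline{g(-\bar z)}$. A holomorphic function $f$ on $\HH$ is a \emph{mock modular form of weight $k$ with shadow $g$} if
\begin{equation*}
\widehat f(\tau)=f(\tau)+I_G(\tau,-\bar\tau)
\end{equation*}
transforms like a modular form of weight $k$ and grows at most exponentially at the cusps.
\end{defi}

These functions form a vector space, on which the shadow is an antilinear map. Its kernel consists of the weakly holomorphic modular forms.

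\begin{propo}
\label{prop:mock}
A mock modular form of weight $k$ is admissible of weight $k$. It is nondegenerate if its shadow is nonzero and $k\notin\Z_{\leq0}$.
\end{propo}

\begin{proof}
\emph{The functional equation.} Put $F(\tau,z)=f(\tau)+I_G(\tau,z)$, and define $\widetilde F$ and $\widetilde G$ by
\begin{equation*}
F(\tau,z)=\tau^{-k}\widetilde F(-1/\tau,-1/z),\qquad\widetilde G(-1/z)=e^{i\pi k}z^{2-k}G(z).
\end{equation*}
Then $\widetilde G$ is again a modular form of weight $2-k$. The substitution $(\tau,z)\mapsto(-1/\tau,-1/z)$ multiplies $X^{-k}$ by $(-i\tau)^k(-iz)^k$. So \eqref{eq:dI} gives $\partial_z\widetilde F(\tau,z)=i\widetilde G(z)X^{-k}$, and
\begin{equation*}
\widetilde f(\tau):=\widetilde F(\tau,z)-I_{\widetilde G}(\tau,z)
\end{equation*}
does not depend on $z$.

Since multipliers have finite order, we may choose $N$ such that $G$ and $\widetilde G$ are $N$-periodic and $\widehat f|_k\gamma_1=\widehat f|_k\gamma_2=\widehat f$. Then $F(\tau,-\bar\tau)$ and $\widetilde F(\tau,-\bar\tau)$ are $N$-periodic, the latter by the proof of Lemma~\ref{lem:difference}. So are $I_G(\tau,-\bar\tau)$ and $I_{\widetilde G}(\tau,-\bar\tau)$, and hence $f$ and $\widetilde f$. Taking $z=i$, we obtain \eqref{eq:funceq} with
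\begin{equation}
\label{eq:psi_mock}
\psi(\tau)=\tau^{-k}I_{\widetilde G}(-1/\tau,i)-I_G(\tau,i).
\end{equation}

For $z=i$ we have $X=1-i\tau$, so \eqref{eq:I} continues holomorphically to all $\tau$ outside the half-line $-i[1,+\infty)$. If $\tau\in\Sigma$, neither $\tau$ nor $-1/\tau$ lies on this half-line. If $\tau\in\pm V$ then $|\arg(-i\tau)|\leq3\pi/4$, so $|X+v|$ is comparable to $1+v+|\tau|$. As $G(i+iv)-G_0$ decays exponentially, $I_G(\tau,i)$ is bounded on $\pm V$ by a constant times a power of $1+|\tau|$. The same holds for $I_{\widetilde G}$. Therefore $\psi$ is moderate.

\smallskip
\emph{Nondegeneracy.} Assume that $g\neq0$ and $k\notin\Z_{\leq0}$. The weight of $G$ is positive, so $G$ is not constant. Let $\nu_0$ be the least $\nu>0$ with $G_\nu\neq0$. Denote by $J(X)$ the integral in \eqref{eq:I} for $z=i$. By Taylor's formula, as $X\to+\infty$ it has the asymptotic expansion
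\begin{equation}
\label{eq:asymptotic}
J(X)\sim\sum_{n\geq0}\binom{-k}{n}\mu_nX^{-k-n},
\end{equation}
where
\begin{equation*}
\mu_n=\int_0^\infty v^n\bigl(G(i+iv)-G_0\bigr)dv=n!\sum_{\nu>0}\frac{G_\nu e^{-2\pi\nu}}{(2\pi\nu)^{n+1}}.
\end{equation*}
The last sum is equivalent to its term $\nu=\nu_0$ as $n\to\infty$. Also $|\binom{-k}n|\sim n^{k-1}/|\Gamma(k)|$, because $k\notin\Z_{\leq0}$. So the coefficients in \eqref{eq:asymptotic} grow faster than any exponential.

Suppose that $f$ is degenerate. Set $\tau=i(X-1)$ in \eqref{eq:psi_mock}, and recall that $I_{\widetilde G}(\cdot,i)$ is holomorphic at $0$. For large $X$ we get
\begin{equation*}
J(X)=X^{1-k}U_1(1/X)+U_2(1/X)+c\log X,
\end{equation*}
with a constant $c$ and convergent power series $U_1,U_2$. This contradicts the uniqueness of asymptotic expansions.
\end{proof}

\section{Sufficient conditions for differential independence}
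\label{sec:independence}

In this section we prove the following criterion, and then apply it to the series of Section~\ref{sec:continuation}.

\begin{theo}
\label{thm:criterion}
Let $f_1,\ldots,f_r$ be admissible functions of weights $s_1,\ldots,s_r\in\C\setminus\Z_{\leq0}$. Assume that, for each $s$, no linear combination $\sum_{j:\,s_j=s}c_jf_j$ with complex coefficients, not all zero, is degenerate. Then $f_1,\ldots,f_r$ are differentially independent over $K$.
\end{theo}

\begin{rem}
\label{rem:base}
The differential transcendence degree is additive in towers \cite[Chapter II]{Ko}. So a family which is differentially independent over $K$ remains so after adjoining to $K$ any differentially algebraic functions, together with their derivatives. This applies to quasimodular forms and to weakly holomorphic modular forms: they are algebraic over $\C(\zeta_q(2),\zeta_q(4),\zeta_q(6))$, which is a differential field by Ramanujan's system \cite{Za2}.
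\end{rem}

\subsection{Background on difference algebras}
By a \emph{difference algebra} we mean a nonzero commutative $\C$-algebra $A$ with two $\C$-algebra endomorphisms $\gamma_1,\gamma_2$. They need not commute or be onto. We put
\begin{equation*}
\delta a=(\gamma_1a-a,\ \gamma_2a-a)\in A\times A.
\end{equation*}
An ideal is \emph{stable} if both endomorphisms send it into itself. We call $A$ \emph{simple} if $\ker\delta=\C$ and its only stable ideals are $0$ and $A$.

For a field with one automorphism, the next two statements are classical \cite{Ka,HS}, and they underlie the criterion used in \cite{DHRS,DR}. We check that they hold in our setting.

\begin{lemma}
\label{lem:adjoin}
Let $A$ be simple. Extend $\gamma_1,\gamma_2$ to the polynomial ring $A[T]$ in such a way that $\delta T$ lies in $A\times A$ but not in $\delta A$. Then:
\begin{enumerate}
\item every $P\in A[T]$ with $\delta P\in A\times A$ belongs to $\C T+A$;
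\item $A[T]$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P=\sum a_jT^j$ have degree $d\geq1$, with $\delta P\in A\times A$. The coefficient of $T^d$ in $\delta P$ is $\delta a_d$. It vanishes, so $a_d\in\C^*$. The coefficient of $T^{d-1}$ is then $d\,a_d\,\delta T+\delta a_{d-1}$, which is nonzero by assumption. Hence $d=1$ and $\delta P\neq0$. This proves (1), and shows that the kernel of $\delta$ on $A[T]$ is $\C$.

Let $I$ be a nonzero stable ideal, and let $d$ be the least degree of its nonzero elements. The coefficients of $T^d$ in the elements of $I$ of degree at most $d$ form a nonzero stable ideal of $A$. So $I$ contains a monic $P$ of degree $d$. Both components of $\delta P$ lie in $I$ and have smaller degree, so they vanish. Thus $P\in\C$, and $I=A[T]$.
\end{proof}

\begin{propo}
\label{prop:galois}
Let $A\subset A'$ be difference algebras, with $A$ simple. Let $u_1,\ldots,u_p\in A'$ satisfy $\delta u_j\in A\times A$. If a nonzero polynomial over $A$ vanishes at $(u_1,\ldots,u_p)$, then there exist $c_1,\ldots,c_p\in\C$, not all zero, and $a\in A$ such that
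\begin{equation*}
\delta(c_1u_1+\cdots+c_pu_p)=\delta a.
\end{equation*}
\end{propo}

\begin{proof}
Assume that there is no such relation. Make $A[T_1,\ldots,T_p]$ into a difference algebra by setting $\delta T_j=\delta u_j$. By Lemma~\ref{lem:adjoin}(2), $A[T_1]$ is simple. By Lemma~\ref{lem:adjoin}(1), no nontrivial linear combination of $\delta T_2,\ldots,\delta T_p$ lies in $\delta(A[T_1])$. By induction, $A[T_1,\ldots,T_p]$ is simple. The kernel of the evaluation map $T_j\mapsto u_j$ is a proper stable ideal, so it is zero.
\end{proof}

\subsection{A derivation commuting with the substitutions}
Proposition~\ref{prop:galois} does not apply directly to the derivatives of an admissible function, because $d/d\tau$ does not commute with $\gamma_2$. We therefore enlarge the base. Let
\begin{equation*}
\mathcal A=\bigoplus_{s\in\C}K\lambda^s\ \subset\ \mathcal B=\bigoplus_{s\in\C}\mer\lambda^s,
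\end{equation*}
where the $\lambda^s$ are symbols with $\lambda^s\lambda^{s'}=\lambda^{s+s'}$ and $\lambda^0=1$. Let $Z$ be a further indeterminate. We make $\mathcal A[Z]\subset\mathcal B[Z]$ into difference algebras by setting, for $e=1,2$,
\begin{equation*}
\gamma_e(h\lambda^s)=(h|_s\gamma_e)\lambda^s,\qquad\gamma_1Z=Z,\qquad\gamma_2Z=Z-\frac N{N\tau+1}\lambda^2.
\end{equation*}
Note that
\begin{equation}
\label{eq:deltaZ}
\gamma_2Z-Z=(\tau^{-1}|_2\gamma_2-\tau^{-1})\lambda^2.
\end{equation}

\begin{lemma}
\label{lem:simple}
The algebra $\mathcal A$ is simple and $\delta Z\notin\delta\mathcal A$. Consequently $\mathcal A[Z]$ is simple.
\end{lemma}

\begin{proof}
If $\delta(\sum h_s\lambda^s)=0$, then each $h_s$ is constant by Lemma~\ref{lem:rigid}(1). The relation $(N\tau+1)^{-s}h_s=h_s$ then forces $h_s=0$ for $s\neq0$. So $\ker\delta=\C$.

In a nonzero stable ideal, choose a nonzero element $P=\sum h_s\lambda^s$ with as few terms as possible. After multiplying by a unit we may assume that $h_0=1$. The components of $\delta P$ have fewer terms, so they vanish. Hence $P=1$, and $\mathcal A$ is simple.

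If $\delta Z\in\delta\mathcal A$, the coefficient of $\lambda^2$ gives an $N$-periodic $h\in K$ with $h|_2\gamma_2-h=-N/(N\tau+1)$. By Lemma~\ref{lem:rigid}(1) the function $h$ is constant, but no constant satisfies this equation. The last assertion follows from Lemma~\ref{lem:adjoin}.
\end{proof}

Let $R$ be the derivation of $\mathcal B[Z]$ defined by
\begin{equation*}
Rh=h'\lambda^2\quad(h\in\mer),\qquad R\lambda^s=sZ\lambda^s,\qquad RZ=Z^2.
\end{equation*}
It preserves $\mathcal A[Z]$. It is an algebraic form of the Maass--Shimura raising operator \cite[Section 5]{Za2}, with $Z$ standing for $\lambda^2/(\tau-\bar\tau)$. We write $(s)_n=s(s+1)\cdots(s+n-1)$.

\begin{lemma}
\label{lem:R}
The derivations $R$ and $\partial_Z=\partial/\partial Z$ commute with $\gamma_1$ and $\gamma_2$. For $f\in\mer$,
\begin{equation}
\label{eq:Rn}
R^n(f\lambda^s)=\sum_{m=0}^n\binom nm(s+m)_{n-m}\,f^{(m)}\lambda^{s+2m}Z^{n-m}.
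\end{equation}
\end{lemma}

\begin{proof}
The commutation is clear for $\partial_Z$, and for $R$ with $\gamma_1$. For $R$ with $\gamma_2$ it is enough to check it on generators. With $\rho=N\tau+1$ we have
\begin{align*}
R\gamma_2h&=\rho^{-2}(h'\circ\gamma_2)\lambda^2=\gamma_2Rh,\\
R\gamma_2\lambda^s&=s(Z-N\lambda^2/\rho)\rho^{-s}\lambda^s=\gamma_2R\lambda^s,\\
R\gamma_2Z&=Z^2-2NZ\lambda^2/\rho+N^2\lambda^4/\rho^2=\gamma_2RZ.
\end{align*}
Formula \eqref{eq:Rn} follows by induction on $n$, from
\begin{equation*}
R\bigl(f^{(m)}\lambda^{s+2m}Z^{n-m}\bigr)=f^{(m+1)}\lambda^{s+2m+2}Z^{n-m}+(s+n+m)f^{(m)}\lambda^{s+2m}Z^{n-m+1}
\end{equation*}
and the identity $\binom n{m-1}(s+m-1)+\binom nm(s+n+m)=\binom{n+1}m(s+n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $u_{j,n}=R^n(f_j\lambda^{s_j})\in\mathcal B[Z]$. By Lemma~\ref{lem:difference}, the components of $\delta u_{j,0}$ lie in $\mathcal A$. By Lemma~\ref{lem:R}, those of $\delta u_{j,n}$ lie in $\mathcal A[Z]$.

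Suppose that the $f_j^{(n)}$ with $n\leq n_0$ are algebraically dependent over $K$. By \eqref{eq:Rn}, the $u_{j,n}$ with $n\leq n_0$ are obtained from them by a triangular linear substitution over $\mathcal A[Z]$. Its diagonal entries $\lambda^{s_j+2n}$ are units, so it is invertible. Hence the $u_{j,n}$ satisfy a nonzero polynomial relation over $\mathcal A[Z]$. Lemma~\ref{lem:simple} and Proposition~\ref{prop:galois} give constants $c_{j,n}$, not all zero, and $a\in\mathcal A[Z]$ such that
\begin{equation}
\label{eq:telescoper}
\delta\Bigl(\sum_{j,n}c_{j,n}u_{j,n}\Bigr)=\delta a.
\end{equation}

Now let $n$ be the largest index for which some $c_{j,n}$ is nonzero, and apply $\partial_Z^n$ to \eqref{eq:telescoper}. By Lemma~\ref{lem:R} we obtain
\begin{equation}
\label{eq:lowered}
\delta\Bigl(\sum_jc_jf_j\lambda^{s_j}\Bigr)=\delta(\partial_Z^na),\qquad c_j=n!\,(s_j)_n\,c_{j,n}.
\end{equation}
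Since $s_j\notin\Z_{\leq0}$, the $c_j$ are not all zero. The left-hand side of \eqref{eq:lowered} lies in $\mathcal A\times\mathcal A$. So Lemma~\ref{lem:adjoin}(1) gives $\partial_Z^na=cZ+\sum_sh_s\lambda^s$, with $c\in\C$ and $h_s\in K$.

Let $s$ be the weight of some $f_j$ with $c_j\neq0$, and let $\psi$ be a period function of $f=\sum_{j:\,s_j=s}c_jf_j$. Put $\chi=\psi-c/\tau$ if $s=2$, and $\chi=\psi$ otherwise. In both cases $\chi$ is moderate. We compare the coefficients of $\lambda^s$ in \eqref{eq:lowered}, using Lemma~\ref{lem:difference} and \eqref{eq:deltaZ}:
\begin{equation*}
h_s|_s\gamma_1=h_s\quad\text{and}\quad h_s|_s\gamma_2-h_s=\chi|_s\gamma_2-\chi.
\end{equation*}
By Lemma~\ref{lem:rigid}(1), $h_s$ is constant. By Lemma~\ref{lem:rigid}(2), $\chi-h_s\in\C\tau^{-s}$. Therefore $f$ is degenerate, contrary to the hypothesis.
\end{proof}

\subsection{Differential independence of the series}
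We apply the criterion in three cases.

\subsubsection*{Case of the $q$-zeta values}

\begin{theo}
\label{thm:zeta}
The series $\zeta_q(s)$, where $s$ runs over all complex numbers other than the even integers and the negative integers, are differentially independent over $K$.
\end{theo}

\begin{proof}
The family has one member in each of these weights, and this member is nondegenerate by Corollary~\ref{cor:lambert}(1). Theorem~\ref{thm:criterion} applies to every finite subfamily.
\end{proof}

\begin{coro}
\label{cor:zudilin}
The series $\zeta_q(2)$, $\zeta_q(4)$, $\zeta_q(6)$ and
\begin{equation*}
\Bigl(q\frac d{dq}\Bigr)^n\zeta_q(2m+1),\qquad m,n\geq0,
\end{equation*}
are algebraically independent over $\C(q)$.
\end{coro}

\begin{proof}
The first three are algebraically independent over $\C(q)$ by Mahler's theorem \cite{Ma}. The others are algebraically independent over $\C(q,\zeta_q(2),\zeta_q(4),\zeta_q(6))$ by Theorem~\ref{thm:zeta} and Remark~\ref{rem:base}.
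\end{proof}

\subsubsection*{Case of periodic coefficients}

\begin{theo}
\label{thm:periodic}
For each $k\geq1$, choose a linearly independent family in $\mathcal E_k^-$. The union of these families is differentially independent over $K$.
\end{theo}

\begin{proof}
Combine Corollary~\ref{cor:lambert}(2) and Theorem~\ref{thm:criterion}.
\end{proof}

\begin{ex}
For odd $k$ and $d\geq1$, the series $\zeta_{q^d}(k)$ belongs to $\mathcal E_k^-$: take $\phi(m,n)=1$ if $d\mid m$, and $0$ otherwise. For fixed $k$ these series have distinct valuations. So all of them together are differentially independent. In particular, the odd $q$-zeta values satisfy no modular equation.
\end{ex}

\subsubsection*{Case of mock modular forms}

\begin{theo}
\label{thm:mock}
Consider a family of mock modular forms whose weights are not in $\Z_{\leq0}$. Assume that, in each weight, their shadows are linearly independent. Then the family is differentially independent over $K$.
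\end{theo}

\begin{proof}
A nontrivial linear combination of members of the same weight has a nonzero shadow. It is nondegenerate by Proposition~\ref{prop:mock}, so Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{ex}
Consider Ramanujan's third order mock theta function
\begin{equation*}
\sum_{n\geq0}\frac{q^{n^2}}{(1+q)^2(1+q^2)^2\cdots(1+q^n)^2}.
\end{equation*}
Its product with $q^{-1/24}$ is a mock modular form of weight $1/2$, whose shadow is a nonzero multiple of $\sum_{n\equiv1\,(6)}nq^{n^2/24}$, see \cite{Zw,Za3}. It is therefore differentially transcendental. So are the other mock theta functions of Ramanujan's last letter. Indeed, up to an additive constant and a power of $q$, each is a mock modular form of weight $1/2$ with nonzero shadow \cite{Za3,BFOR}.
\end{ex}

\begin{ex}
The generating series $-\frac1{12}+\sum_{n\geq1}H(n)q^n$ of the Hurwitz class numbers is a mock modular form of weight $3/2$. Its shadow is a nonzero multiple of $\sum_{n\in\Z}q^{n^2}$, see \cite{Za1}. It is differentially transcendental as well.
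\end{ex}

\section{A characterization of differential algebraicity}
\label{sec:algebraicity}

It remains to treat the series left out by the hypotheses of Section~\ref{sec:independence}. This gives a complete answer for each of the three families.

\begin{theo}
\label{thm:classification}
The following holds.
\begin{enumerate}
\item For $s\in\C$, the series $\zeta_q(s)$ is differentially algebraic if and only if $s\in2\Z$.
\item A finite sum $\sum_k(f_k^++f_k^-)$, with $f_k^\pm\in\mathcal E_k^\pm$, is differentially algebraic if and only if all the $f_k^-$ vanish.
\item A mock modular form of weight $k<2$ is differentially algebraic if and only if its shadow vanishes or $k\in\Z_{\leq0}$.
\end{enumerate}
\end{theo}

A \emph{quasi-polynomial} is a function on $\Z$ given by a finite sum $a(n)=\sum_{j\geq0}a_j(n)n^j$, where the $a_j:\Z\to\C$ are periodic.

\begin{coro}
\label{cor:product}
Let $a$ be a quasi-polynomial. The product $\prod_{n\geq1}(1-q^n)^{-a(n)}$ is differentially algebraic if and only if $a(-n)=a(n)$ for all $n$.
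\end{coro}

We make three comments before giving the proofs.

\smallskip
$\bullet$ With $a(n)=n$, Corollary~\ref{cor:product} shows that the generating series of plane partitions is differentially transcendental.

\smallskip
$\bullet$ Let $S$ be a set of residue classes modulo $M$. The series counting partitions with all parts in $S$ is differentially algebraic if and only if $S=-S$. This holds for the Rogers--Ramanujan products, and fails for partitions into parts congruent to $1$ modulo $3$.

\smallskip
$\bullet$ The condition on the weights in Theorem~\ref{thm:criterion} cannot be removed. The series $\zeta_q(0)=-\log\prod(1-q^n)$ is differentially algebraic. It is nevertheless nondegenerate, since the transformation law of the Dedekind eta function puts a term in $\log\tau$ in its period function.

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
We use repeatedly that sums of differentially algebraic functions are differentially algebraic, and that a function is differentially algebraic if and only if its derivative is.

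(1) For $s=2,4,6,\ldots$ the series is a quasimodular form plus a constant, so it is differentially algebraic by Remark~\ref{rem:base}. For an integer $s\leq0$, formula \eqref{eq:zeta} gives
\begin{equation*}
\Bigl(q\frac d{dq}\Bigr)^{1-s}\zeta_q(s)=\zeta_q(2-s),
\end{equation*}
so $\zeta_q(s)$ and $\zeta_q(2-s)$ have the same nature. Theorem~\ref{thm:zeta} covers all other values of $s$.

(2) The space $\mathcal E_k^+$ is spanned by the series attached to the functions
\begin{equation*}
\phi(m,n)=\mathbf 1_{m\equiv u\,(M)}\,e^{2\pi ivn/M}+(-1)^k\,\mathbf 1_{m\equiv-u\,(M)}\,e^{-2\pi ivn/M},
\end{equation*}
with $M\geq1$ and $u,v\in\Z$. Up to additive and multiplicative constants, these are Hecke's Eisenstein series of weight $k$ and level $M$, evaluated at $M\tau$. They are modular for $k\neq2$ and quasimodular for $k=2$, see \cite[Chapter 4]{DS}. So $\sum f_k^+$ is differentially algebraic. By Theorem~\ref{thm:periodic}, the nonzero $f_k^-$ are differentially independent. If there is at least one, their sum is differentially transcendental.

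(3) If the shadow vanishes, $f$ is a weakly holomorphic modular form, hence differentially algebraic. If $k\in\Z_{\leq0}$, then \eqref{eq:I} is a polynomial in $\tau$ whose derivative of order $1-k$ is constant. So $f^{(1-k)}$ differs by a constant from $\partial_\tau^{1-k}\widehat f$. The latter is a weakly holomorphic modular form of weight $2-k$, by Bol's identity \cite[Chapter 5]{BFOR}. Thus $f$ is again differentially algebraic. Theorem~\ref{thm:mock} covers the remaining case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
The product $P$ has the same nature as its logarithmic derivative
\begin{equation*}
\frac qP\frac{dP}{dq}=\sum_j\sum_{m,n\geq1}a_j(n)\,n^{j+1}q^{mn}.
\end{equation*}
Write $a_j=a_j^++a_j^-$, with $a_j^\pm(n)=\frac12\bigl(a_j(n)\pm(-1)^ja_j(-n)\bigr)$. The contribution of $a_j^\pm$ belongs to $\mathcal E_{j+2}^\pm$. It is zero only if $a_j^\pm=0$, as one sees by looking at the least $n\geq1$ with $a_j^\pm(n)\neq0$. By Theorem~\ref{thm:classification}(2), $P$ is differentially algebraic if and only if all the $a_j^-$ vanish. Since $a(n)-a(-n)=2\sum_ja_j^-(n)n^j$, this means that $a$ is even.
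\end{proof}

\end{document}
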